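\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\FF{\mathcal F}
\newcommand\GG{\mathcal G}
\newcommand\EE{\mathcal E}
\newcommand\VV{\mathcal V}
\newcommand\NN{\mathcal N}
\newcommand\OO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\bC{\mathbb C}
\newcommand\bP{\mathbb P}
\newcommand\fm{\mathfrak m}
\newcommand\Falg{\FF_{\rm alg}}
\newcommand\Ftr{\FF_{\rm tr}}
\newcommand\Ktr{K_{\rm tr}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Positivity of transcendental foliations]{Positivity of transcendental foliations and the boundary case of the Bogomolov--McQuillan criterion}
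\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cotangent sheaf of the transcendental part of any foliation on a normal projective variety is weakly positive after a twist by its determinant. We use this to settle the boundary case of the Bogomolov--McQuillan algebraicity criterion: a foliation of non-negative minimal slope is algebraically integrable modulo Hermitian flat sheaves. No assumption is made on stability or on singularities.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to determine what the absence of algebraic curves in the leaves of a foliation imposes on its tangent sheaf. We obtain a positivity theorem which holds for every foliation, and we deduce from it algebraicity criteria in situations where the classical ones give no information.

\subsection*{Algebraicity results}

Let $\FF$ be a foliation on a polarized projective variety. If its minimal slope $\mu_{\min}(\FF)$ is positive, then its leaves are algebraic. This criterion is due to Bogomolov--McQuillan \cite{BM16} and Bost \cite{Bost01}; see also \cite{KST07}, and \cite{CP19} for slopes with respect to movable classes. It fails when $\mu_{\min}(\FF)=0$, as is shown by irrational linear foliations on abelian varieties. In those examples the tangent sheaf is flat, and the problem is whether flatness is the only obstruction.

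Earlier work on this problem has concentrated on stable foliations with numerically trivial canonical class. For these, Pereira and Touzet \cite{PT13} proposed that $c_2(\FF)\not\equiv0$ should force algebraic leaves. Druel \cite{Druel18} studied the case of rank at most three. H\"oring and Peternell \cite{HP19} treated the case in which all symmetric powers of $\FF$ are stable and the variety is smooth in codimension two. These results are central to the singular Beauville--Bogomolov decomposition.

We solve the problem in general. Denote by $\Falg\subset\FF$ the largest algebraically integrable subfoliation, and put $\Ftr=(\FF/\Falg)^{**}$.

\begin{thm}[= Theorem \ref{t_flat}]\label{i_flat}
Let $\FF$ be a foliation on a normal polarized projective variety $X$. Suppose that $\mu_{\min}(\FF)\geq0$, or more generally that $\deg\Ftr\geq0$.

Then $\Ftr$ is semistable of degree zero and its Jordan--H\"older factors are Hermitian flat. If $X$ is smooth, then $\Ftr$ is a numerically flat vector bundle.
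\end{thm}

The sheaf $\FF$ may have any number of positive, flat and non-flat factors, and we do not need to know how the Lie bracket mixes them. The singularities of $X$ may be worse than log canonical. The resulting criterion applies to subsheaves which need not be integrable.

\begin{thm}[= Theorem \ref{t_crit}]
Let $X$ be a normal polarized projective variety and let $\cS\subset T_X$ be a subsheaf with $\mu_{\min}(\cS)\geq0$. Suppose that every morphism from $\cS$ to a Hermitian flat sheaf is zero.

Then the foliation generated by $\cS$ is algebraically integrable.
\end{thm}

\subsection*{Positivity results}

Let $\FF$ be a purely transcendental foliation on a projective manifold. By \cite{CP19}, every torsion free quotient of $\FF^*$ has pseudo-effective determinant, and by \cite[\S8]{Druel18} the tautological class of $\FF^*$ is pseudo-effective. The first property also holds for the cotangent bundle of a K3 surface. The second holds for any sheaf with a trivial direct summand. So the two together cannot detect flatness. The next result can. We write $\Ktr=\det\Ftr^*$.

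\begin{thm}[= Theorem \ref{t_wp}]\label{i_wp}
Let $\FF$ be any foliation on a normal projective variety. Then $\Ktr$ and $\Ftr^*\otimes\Ktr$ are weakly positive.
\end{thm}

In particular, if $\FF$ is sufficiently unstable on a curve through a very general point, then its leaves contain algebraic curves, even when $K_\FF$ is ample; see Corollary \ref{c_curves}. We do not know whether the twist by $\Ktr$ can be removed.

The proofs have three steps. We first show that on a general leaf of a purely transcendental foliation, polynomials of degree $k$ generate jets of order much larger than $k$. The argument differentiates with respect to the base point, as in the work of Ein, K\"uchle and Lazarsfeld \cite{EKL95} on Seshadri constants.

Next we take determinants of bundles of jets, in the spirit of Pereira's extactic divisors \cite{Pereira01}. We use weighted jets, with weight $1$ along a subspace of the tangent space and weight $2$ in the other directions. These weights do not depend on coordinates, so the determinants are line bundles on a Grassmann bundle. The inequality they give is analogous to the one satisfied by normal bundles of exceptional curves, cf.~\cite{Nakayama90}.

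Finally we pass from weak positivity to flatness. On a manifold this step is known \cite{HP19,HIM22}. On a normal variety we avoid second Chern classes altogether. Using the holonomy groups of Balaji and Koll\'ar \cite{BK08}, we show that the Narasimhan--Seshadri metrics on complete intersection curves glue.

\section{Preliminaries}

\subsection*{Notations and conventions}

We work over $\bC$. Throughout, $X$ is a normal projective variety of dimension $n\geq2$ and $A$ is a very ample line bundle on $X$. Degrees, slopes and stability are taken with respect to $A^{n-1}$. An open subset is \emph{big} if its complement has codimension at least two.

Tensor operations on reflexive sheaves are followed by the reflexive hull. By the \emph{Jordan--H\"older factors} of a semistable sheaf we also mean their reflexive hulls. A holomorphic section of a reflexive sheaf over a big open set extends to $X$, and is therefore algebraic. For a vector bundle $\VV$, we denote by $\bP(\VV)$ the bundle of lines in $\VV$.

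\subsection{Algebraic and transcendental parts}\label{ss_parts}

A \textbf{foliation} is a saturated subsheaf $\FF\subset T_X$ closed under the Lie bracket. It is \textbf{algebraically integrable} if it is the foliation by fibres of a rational map. It is \textbf{purely transcendental} if no algebraic curve through a very general point is tangent to it.

For every $\FF$ there are a dominant rational map $\pi\colon X\dashrightarrow W$ with irreducible general fibre and a purely transcendental foliation $\GG$ on $W$ such that $\FF=\pi^{-1}\GG$; see \cite[Lemma 2.4]{LPT18}. The foliation by fibres of $\pi$ is $\Falg$. Our statements are trivial when $\Ftr=0$, and we exclude this case from their proofs.

\subsection{Weak positivity}

\begin{definition}
A reflexive sheaf $\EE$ is \textbf{weakly positive} if for every $a>0$ there is $b>0$ such that $\Sym^{ab}\EE\otimes A^b$ is generated by global sections at the generic point.
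\end{definition}

\begin{lem}\label{l_wp}
Let $\EE$ be a reflexive sheaf. Suppose that for every $\epsilon>0$ there are $m>0$ and $0\leq l\leq\epsilon m$ such that the sections of $\Sym^m\EE\otimes A^l$ have no common zero on a general fibre of $\bP(\EE^*)$. Then $\EE$ is weakly positive.
\end{lem}

\begin{proof}
Let $Q\subset\Sym^m\EE_\eta$ be the span of these sections at the generic point $\eta$. By the Nullstellensatz, the ideal generated by $Q$ contains all forms of degree at least some $c\geq m$. Hence for every $N$ we may write
\[
\Sym^N\EE_\eta=Q^b\cdot\Sym^{N-mb}\EE_\eta,\qquad 0\leq N-mb<c.
\]
Choose $c'>0$ so that $\EE\otimes A^{c'}$ is globally generated. Then $\Sym^N\EE\otimes A^{\lfloor\epsilon N\rfloor+cc'}$ is generically generated for all $N$. We conclude by taking $\epsilon<1/a$ and $N$ a large multiple of $a$.
\end{proof}

\subsection{Flat sheaves}

A reflexive sheaf is \textbf{Hermitian flat} if its restriction to $X_{\rm reg}$ comes from a unitary representation of $\pi_1(X_{\rm reg})$. This may be checked on any big open subset of $X_{\rm reg}$. A vector bundle on a projective manifold is \textbf{numerically flat} if it has a filtration by subbundles with Hermitian flat quotients.

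By the Narasimhan--Seshadri theorem, a stable bundle of degree zero on a smooth projective curve has a flat Hermitian metric, unique up to a constant, whose monodromy is irreducible. Once its determinant is fixed, this metric varies smoothly in families, by the implicit function theorem.

We will use the following results.

\begin{thm}[{\cite[Theorem 20]{BK08}}]\label{t_BK}
Let $\VV$ be a stable reflexive sheaf of degree zero on $X$, locally free at a smooth point $x$. There is a reductive group $G\subset{\rm GL}(\VV_x)$ with the following properties.
\begin{enumerate}
\item Every $G$-invariant subspace of $\VV_x^{\otimes a}\otimes(\VV_x^*)^{\otimes b}$ is the fibre of a direct summand of $\VV^{\otimes a}\otimes(\VV^*)^{\otimes b}$.
\item For $d\gg0$, let $C$ be a very general complete intersection of $n-1$ members of $|A^d|$ through $x$. Then $\VV|_C$ is stable and its monodromy group is Zariski dense in $G$.
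\end{enumerate}
\end{thm}

\begin{thm}\label{t_smooth}
Suppose that $X$ is smooth.
\begin{enumerate}
\item {\rm(\cite[Theorem 1.8]{HP19}, \cite[Theorem 1.2]{HIM22})} A weakly positive vector bundle with $c_1\equiv0$ is numerically flat.
\item {\rm(\cite[Theorem 2]{Simpson92})} A semistable reflexive sheaf with $c_1\equiv0$ and $c_2\cdot A^{n-2}=0$ is a numerically flat vector bundle.
\end{enumerate}
\end{thm}

\section{Jets along transcendental leaves}\label{s_jets}

Let $\GG$ be a purely transcendental foliation of rank $r\geq1$ on a variety $W$. After shrinking, $W={\rm Spec}\,R$ is smooth and $\GG$ is generated by commuting vector fields $D_1,\dots,D_r$, with $D_it_h=\delta_{ih}$ for some $t_1,\dots,t_r\in R$. We embed $W$ in an affine space so that the $t_i$ are among the coordinates. Let $R_k\subset R$ be the image of the polynomials of degree at most $k$. We write $L_x$ for a small piece of the leaf through $x$.

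This section is devoted to the following statement.

\begin{thm}\label{t_jets}
For every $c>0$ there are integers $k\geq1$ and $j\geq ck$ such that the map
$R_k\to\OO_{L_x,x}/\fm_x^j$
is surjective for general $x\in W$.
\end{thm}

\subsection{A zero estimate}

Let $K=\bC(W)$, $S=K\otimes_\bC R$ and $S_k=K\otimes_\bC R_k$. We view $s\in S$ as a function $s(x,y)$, rational in $x$ and regular in $y$. Let $\Delta\colon S\to K$ be the restriction to the diagonal and let $\mathfrak p$ be its kernel. Put $D_i'=D_i\otimes1$ and $D_i''=1\otimes D_i$.

Taylor expansion along the generic leaf is the homomorphism of $K$-algebras
\[
\tau\colon S\to K[[T_1,\dots,T_r]],\qquad
\tau(s)=\sum_\alpha\Delta\big((D'')^\alpha s\big)\frac{T^\alpha}{\alpha!}.
\]
Let $\ord(s)$ be the order of the series $\tau(s)$. Since $\Delta D_i'=D_i\Delta-\Delta D_i''$, we have
\begin{equation}\label{e_diff}
D_i'(S_k)\subset S_k,\qquad \ord(D_i's)\geq\ord(s)-1.
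\end{equation}

\begin{lem}\label{l_zero}
Let $M\geq1$ be an integer. Let $I\subset\mathfrak p$ be the ideal of $S$ generated by the elements $s\in S_k$ with $\ord(s)\geq Mk$, for all $k\geq1$. Then $\mathfrak p$ is a minimal prime of $I$.
\end{lem}

\begin{proof}
Suppose not. Then there is a prime $\mathfrak q$ with $I\subset\mathfrak q\subset\mathfrak p$ and $\dim S/\mathfrak q=1$. It defines an irreducible subvariety $Z\subset W\times W$ of dimension $\dim W+1$ which contains the diagonal. Let $p_1,p_2\colon Z\to W$ be the projections, and let $Z^\circ$ be the locus where $p_1$ is smooth. At each point of $Z^\circ$ the space $\Theta=(dp_1)^{-1}(\GG)$ has dimension $r+1$.

\medskip
{\bf Step 1.} \emph{We show that $dp_2$ is nowhere injective on $\Theta$.}

Otherwise it is injective at a very general point $(x,y)\in Z^\circ$. The germ $\Sigma$ of $p_1^{-1}(L_x)$ at $(x,y)$ is then a manifold of dimension $r+1$ which is embedded by $p_2$. Hence
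\[
p_2^*\colon R_k\to\OO_\Sigma/\fm_{(x,y)}^{k+1}
\]
is surjective for all $k$.

Let $f\in R_k$ vanish on $L_x$ to order at least $(M+1)k$ at $x$. This is a linear condition on $f$, and its rank at the very general point $x$ equals its generic rank. So $f=s(x,\cdot)$ for some $s\in S_k$ which is regular at $x$ and has $\ord(s)\geq(M+1)k$. By \eqref{e_diff}, the functions $(D')^\alpha s$ with $|\alpha|\leq k$ belong to $I$, and thus vanish on $Z$.

For $(x',y')\in\Sigma$, Taylor's formula in the first variable now gives
\[
f(y')=s(x,y')=\sum_{|\alpha|>k}\big((D')^\alpha s\big)(x',y')\,\frac{(t(x)-t(x'))^\alpha}{\alpha!}.
\]
Therefore $p_2^*f\in\fm_{(x,y)}^{k+1}$. Comparing codimensions in $R_k$, we get
\[
\binom{k+r+1}{r+1}\leq\binom{(M+1)k+r-1}{r},
\]
which is false for large $k$.

\medskip
{\bf Step 2.} \emph{We produce an algebraic curve in a general leaf.}

Take $x$ general and put $L=L_x$. Over a neighbourhood of $x$ the fibres of $p_1$ are curves with only finitely many points outside $Z^\circ$. So $p_1^{-1}(L)$ has pure dimension $r+1$, and its intersection with $Z^\circ$ is dense. Let $Z'$ be a local irreducible component of $p_1^{-1}(L)$ at $(x,x)$ which contains the diagonal $\Delta_L$ of $L$.

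By Step 1, the generic rank of $p_2|_{Z'}$ is at most $r$. Hence no fibre of $p_2|_{Z'}$ has an isolated point. Consider the analytic set $Z''=Z'\cap p_2^{-1}(L)$, which is a union of such fibres and contains $\Delta_L$. If it had dimension $r$ at $(x,x)$, it would coincide with $\Delta_L$ near a general point of $\Delta_L$. That point would be isolated in its fibre, which is impossible. Thus $Z''=Z'$ near $(x,x)$, that is, $Z'\subset L\times L$.

The germ $Z'\cap p_1^{-1}(x)$ has positive dimension. So a branch of the algebraic curve $p_2(p_1^{-1}(x))$ through $x$ lies in $L$. This contradicts the assumption that $\GG$ is purely transcendental.
\end{proof}

\subsection{Proof of Theorem \ref{t_jets}}

\begin{proof}
Fix an integer $M>c$ and put $\fm=(T_1,\dots,T_r)$. Each $T_i$ belongs to $\tau(\mathfrak p\cap S_1)$, and $\tau$ sends $S\setminus\mathfrak p$ to units. By Lemma \ref{l_zero}, the ideal generated by $\tau(I)$ is therefore $\fm$-primary.

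Choose finitely many of the given generators of $I$ which generate it, and raise them to suitable powers. We obtain $k_0\geq1$ and $s_1,\dots,s_h\in S_{k_0}$ such that the ideal $\mathfrak b=(\tau(s_1),\dots,\tau(s_h))$ satisfies
\[
\fm^N\subset\mathfrak b\subset\fm^{Mk_0}
\]
for some $N$. In particular $K[[T]]=\tau(S_N)+\mathfrak b$. Multiplying by monomials in the $\tau(s_i)$, we find by induction on $b$ that
\[
K[[T]]=\tau(S_{N+bk_0})+\mathfrak b^b.
\]
So $S_k\to K[[T]]/\fm^j$ is surjective for $k=N+bk_0$ and $j=bMk_0$. This is the map in the statement, taken at the generic point of $W$. For large $b$ we have $j\geq ck$.
\end{proof}

\section{A positivity theorem}

In this section we prove the following.

\begin{thm}\label{t_wp}
Let $\FF$ be a foliation on $X$. Then $\Ktr$ and $\Ftr^*\otimes\Ktr$ are weakly positive. More generally, if $\EE_1\subsetneq\EE_2\subset\Ftr$ are saturated subsheaves, then
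\[
\det\EE_1^*\otimes\Ktr\qquad\text{and}\qquad(\EE_2/\EE_1)^*\otimes\det\EE_1^*\otimes\Ktr
\]
are weakly positive.
\end{thm}

\subsection{Weighted jets}\label{ss_weighted}

Let $N$ be a germ of a manifold of dimension $r$, and let $E$ be a subspace of dimension $s\geq1$ of its tangent space. We call coordinates $t_1,\dots,t_r$ \emph{adapted} if $E$ is spanned by $\partial/\partial t_1,\dots,\partial/\partial t_s$. We give weight $1$ to $t_1,\dots,t_s$ and weight $2$ to the other coordinates. Let $\mathfrak a_j$ be the ideal generated by the monomials of weight at least $j$. Note that $\fm^j\subset\mathfrak a_j$.

The ideal $\mathfrak a_j$ depends only on $E$. Indeed, $\mathfrak a_1=\fm$ and $\mathfrak a_2=\{f\in\fm: df|_E=0\}$, and $\mathfrak a_j$ is the sum of the products $\mathfrak a_1^a\mathfrak a_2^b$ with $a+2b\geq j$.

Let $\Lambda\subset\mathbb N^r$ be the set of exponents of the monomials of weight less than $j$. These monomials form a basis of $\OO_N/\mathfrak a_j$. Put
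\[
\rho=\#\Lambda,\qquad m_1=\sum_{\alpha\in\Lambda}\alpha_1,\qquad m_2=\sum_{\alpha\in\Lambda}\lfloor\alpha_1/2\rfloor,\qquad e=m_1-2m_2.
\]
Clearly $0\leq e\leq\rho$.

\begin{lem}\label{l_det}
Suppose that $j>r+2$.
\begin{enumerate}
\item We have $m_2\geq\rho\,(j-r-2)/(2r+2)$.
\item Consider a change of adapted coordinates. Let $c_1$ and $c_2$ be the determinants of the induced changes of basis of $E^*$ and of $(T_N/E)^*$. Then the change of monomial basis of $\OO_N/\mathfrak a_j$ has determinant $c_1^{m_1}c_2^{m_2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\leq s$ write $\alpha_i=2\gamma_i+\varepsilon_i$ with $\varepsilon_i\in\{0,1\}$, and for $i>s$ put $\gamma_i=\alpha_i$. For fixed $\varepsilon$, the condition $\alpha\in\Lambda$ reads $|\gamma|\leq d$, for an integer $d\geq(j-r-2)/2$. On this simplex each coordinate has mean $d/(r+1)$. This proves (1). It also shows that $\sum_\Lambda\alpha_i=m_2$ for $i>s$, while $\sum_\Lambda\alpha_i=m_1$ for $i\leq s$.

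Filtering $\OO_N/\mathfrak a_j$ by powers of $\fm$, we see that the determinant in (2) depends only on the linear part of the change of coordinates. It is thus a character of the parabolic group preserving $E$. Such a character is determined by its values on diagonal matrices, and these are given by the sums above.
\end{proof}

\subsection{Sections on Grassmann bundles}

Let $r=\rk\Ftr$, and let $X^\circ\subset X_{\rm reg}$ be the locus where $\Ftr$ is locally free. For $1\leq s\leq r$, let $p\colon\Gr(s,\Ftr)\to X^\circ$ be the bundle of $s$-planes, and let $\cS$ be the tautological subbundle.

\begin{prop}\label{p_grass}
For every $\epsilon>0$ there are $m>0$ and $0\leq l\leq\epsilon m$ such that
\[
(\det\cS^*\otimes p^*\Ktr)^m\otimes p^*A^l
\]
is generated by global sections over $p^{-1}(U)$, for some dense Zariski open set $U\subset X^\circ$.
\end{prop}

\begin{proof}
Write $\FF=\pi^{-1}\GG$ as in \S\ref{ss_parts}. Embed $W$ in an affine space as in \S\ref{s_jets}, and regard $\pi$ as a rational map to the corresponding projective space. Since sections extend in codimension two, we may replace $X^\circ$ by a big open subset. So we may assume that $\pi$ is a morphism on $X^\circ$, and that $\Falg\subset\FF\subset T_X$ are subbundles there. Put $\mathcal B=\pi^*\OO(1)$. Replacing $A$ by a power, we may also assume that $A\otimes\Ktr$ and $A\otimes\mathcal B^{-1}$ have non-zero sections.

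For $x\in X^\circ$, let $N_x$ be the quotient of the germ of the leaf of $\FF$ at $x$ by the leaves of $\Falg$. By the Frobenius theorem, these form a holomorphic family of germs of manifolds with tangent spaces $(\Ftr)_x$. The map $\pi$ is constant on the leaves of $\Falg$, so it descends to $N_x$. For general $x$ it identifies $N_x$ with the leaf of $\GG$ through $\pi(x)$.

We obtain a holomorphic vector bundle $\mathcal J$ of rank $\rho$ on $\Gr(s,\Ftr)$, whose fibre at $(x,E)$ is
\[
\pi^*\OO(k)\otimes\OO_{N_x}/\mathfrak a_j.
\]
It comes with an evaluation map $R_k\otimes\OO\to\mathcal J$. Put $m=m_2+e=m_1-m_2$. By Lemma \ref{l_det}(2),
\begin{align*}
\det\mathcal J&=(\det\cS^*)^{m_1-m_2}\otimes p^*(\Ktr^{m_2}\otimes\mathcal B^{k\rho})\\
&=(\det\cS^*\otimes p^*\Ktr)^m\otimes p^*(\Ktr^{-e}\otimes\mathcal B^{k\rho}).
\end{align*}

Now choose $j\geq ck$ as in Theorem \ref{t_jets}, with $c$ large. Since $\fm^j\subset\mathfrak a_j$, the evaluation map is surjective at $(x,E)$ for general $x$ and \emph{every} $E$. So the sections coming from $\wedge^\rho R_k$ generate $\det\mathcal J$ at these points. We multiply them by a non-zero section of $(A\otimes\Ktr)^e\otimes(A\otimes\mathcal B^{-1})^{k\rho}$. This gives the required sections, with $l=e+k\rho$. By Lemma \ref{l_det}(1),
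\[
\frac lm\leq\frac{(2r+2)(k+1)}{j-r-2},
\]
which is less than $\epsilon$ for $c$ large.
\end{proof}

\subsection{Proof of Theorem \ref{t_wp}}

\begin{proof}
We work on a big open set where $\EE_1$ and $\EE_2$ are subbundles. The case $s=r$ of Proposition \ref{p_grass}, together with Lemma \ref{l_wp}, shows that $\Ktr$ is weakly positive.

If $\EE_1\neq0$, it defines a section of $\Gr(\rk\EE_1,\Ftr)$. Restricting to this section, we find in the same way that $\det\EE_1^*\otimes\Ktr$ is weakly positive.

Finally, $\bP(\EE_2/\EE_1)$ embeds in $\Gr(\rk\EE_1+1,\Ftr)$, and $\det\cS^*$ restricts to $\OO(1)\otimes p^*\det\EE_1^*$. So Lemma \ref{l_wp} applies to $(\EE_2/\EE_1)^*\otimes\det\EE_1^*\otimes\Ktr$. For $\EE_1=0$ and $\EE_2=\Ftr$ this sheaf is $\Ftr^*\otimes\Ktr$.
\end{proof}

\section{Flatness}

We now turn to the main result.

\begin{thm}\label{t_flat}
Let $\FF$ be a foliation on $X$ with $\deg\Ftr\geq0$. Then $\Ftr$ is semistable of degree zero and its Jordan--H\"older factors are Hermitian flat. If $X$ is smooth, then $\Ftr$ is a numerically flat vector bundle.
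\end{thm}

The hypothesis holds when $\mu_{\min}(\FF)\geq0$, because $\FF/\Falg$ is a torsion free quotient of $\FF$.

\subsection{Limits of sections}

\begin{lem}\label{l_limit}
Let $\VV$ be a reflexive sheaf with $\VV^*$ weakly positive, and let $X^\circ\subset X_{\rm reg}$ be the locus where it is locally free. Let $p\colon Y\to X^\circ$ be a dominant morphism from a smooth irreducible quasi-projective variety, and let $\xi\subset p^*\VV$ be a line subbundle.

Then there are a plurisubharmonic function $\varphi\not\equiv-\infty$ on the complement of the zero section of $\xi$, and a Borel function $u$ on the total space of $\VV|_{X^\circ}$, such that
\begin{enumerate}
\item $\varphi(\lambda v)=\varphi(v)+\log|\lambda|$ for $\lambda\in\bC^*$; and
\item $\varphi$ agrees almost everywhere with the pull-back of $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose sections $s_i$ of $\Sym^{m_i}\VV^*\otimes A^{l_i}$, with $l_i/m_i\to0$, which do not vanish identically on $\xi$. Let $\overline Y$ be a smooth projective compactification of $Y$ whose boundary is a divisor, and to which $\xi$ and the map to $X$ extend.

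The sections of $\xi^{-m_i}\otimes p^*A^{l_i}$ induced by the $s_i$ have poles of order $O(m_i)$ along the boundary. To see this, write $\VV$ as a quotient of a vector bundle $\mathcal W$ on $X$. By normality, $s_i$ defines a section of $\Sym^{m_i}\mathcal W^*\otimes A^{l_i}$ on all of $X$. It then suffices to evaluate this section on a fixed rational lift $\xi\dashrightarrow p^*\mathcal W$.

Hence, for a suitable extension $\mathcal M$ of $\xi^{-1}$ to $\overline Y$, each $s_i$ is a regular section of $\mathcal M^{m_i}\otimes p^*A^{l_i}$. Fix smooth metrics on $\mathcal M$ and $A$, and rescale $s_i$ so that its supremum norm on $\overline Y$ is $1$. The functions $m_i^{-1}\log\|s_i\|$ have maximum $0$ and are $\omega$-plurisubharmonic for a fixed K\"ahler form $\omega$. After passing to a subsequence, they converge in $L^1$ and almost everywhere to an $\omega$-plurisubharmonic function $\psi$.

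Put $\varphi(v)=\psi+\log|v|$, using the metric on $\xi$ dual to that of $\mathcal M$. Put $u(v)=\limsup m_i^{-1}\log|s_i(v)|_A$. Then (1) and (2) hold, and $\varphi$ is plurisubharmonic because $l_i/m_i\to0$.
\end{proof}

\begin{cor}\label{c_rank1}
A weakly positive reflexive sheaf $\NN$ of rank one and degree zero is Hermitian flat.
\end{cor}

\begin{proof}
Apply Lemma \ref{l_limit} with $\VV=\NN^*$ and $Y=X^\circ$. We get a singular metric on $\NN|_{X^\circ}$ whose curvature is a positive current. Its restriction to almost every complete intersection curve has mass $\deg\NN=0$. Integrating over these curves, we see that the current vanishes. So the local weights of the metric are pluriharmonic.
\end{proof}

\subsection{Gluing Narasimhan--Seshadri metrics}

\begin{prop}\label{p_stable}
Let $\VV$ be a stable reflexive sheaf on $X$. Suppose that $\det\VV$ is Hermitian flat of degree zero and that $\VV^*$ is weakly positive. Then $\VV$ is Hermitian flat.
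\end{prop}

\begin{proof}
Let $X^\circ\subset X_{\rm reg}$ be the locus where $\VV$ is locally free, and fix $x\in X^\circ$. Take $G$ and $d\gg0$ as in Theorem \ref{t_BK}. Let $B$ be the Zariski open set of $(n-1)$-tuples of members of $|A^d|$ through $x$ which cut out a smooth curve $C\subset X^\circ$ with $\VV|_C$ stable. We write $C\in B$, and we let $\mathcal U\to B$ be the universal curve.

Away from $B\times\{x\}$, the map $\mathcal U\to X^\circ$ is smooth with irreducible fibres. Its image $U$ is a big open set. At each $y\in U$, the tangent lines to the curves of $B$ through $y$ fill a dense open subset of $\bP(T_yX)$.

Fix a flat metric on $\det\VV$. For $C\in B$, let $h_C$ be the flat metric on $\VV|_C$ with this determinant. We will show that $h_C(y)$ does not depend on $C$.

\medskip
{\bf Step 1.} \emph{We construct a cone which is parallel along every $C\in B$.}

Choose a closed orbit $O\subset\bP(\VV_x)$ of $G$. It is cut out by a $G$-invariant space of forms of some degree $a$. By Theorem \ref{t_BK}(1), this space is the fibre of a direct summand of $\Sym^a\VV^*$. Let $\mathcal C\subset\VV|_{X^\circ}$ be the cone on which this summand vanishes.

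A holomorphic direct summand of a Hermitian flat bundle on a projective curve is parallel. So for every $C\in B$, the bundle $Y_C=\bP(\mathcal C|_C)$ is a flat bundle over $C$ with fibre $O$. Since the monodromy is irreducible, $\mathcal C_y$ spans $\VV_y$ for all $y\in C$.

For very general $C$, the closure of the monodromy group is compact and Zariski dense in $G$. It is thus a maximal compact subgroup, and it acts transitively on the projective orbit $O$. Hence every horizontal leaf of $Y_C$ is dense. In particular $Y_C$ is connected. The $Y_C$, for $C\in B$, form a fibre bundle $Y\to\mathcal U$, and $Y$ is a smooth irreducible quasi-projective variety.

\medskip
{\bf Step 2.} \emph{We compare the metrics on the cone.}

Apply Lemma \ref{l_limit} to $Y$ and its tautological line bundle. For almost every $C$, the function $\varphi(v)-\log|v|_{h_C}$ on the compact manifold $Y_C$ is not identically $-\infty$. It is upper semicontinuous. It is subharmonic on horizontal leaves, because flat sections are holomorphic and have constant norm. The set where it attains its maximum is therefore closed and a union of leaves. By Step 1, the function is constant.

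By Lemma \ref{l_limit}(2) and Fubini's theorem, for almost every $(C,y)\in\mathcal U$ the function $u(v)-\log|v|_{h_C}$ is constant almost everywhere on $\mathcal C_y$. The function $u$ does not depend on $C$. So for almost every $y\in U$ and almost all curves $C,C'$ through $y$, the norms defined by $h_C$ and $h_{C'}$ are proportional on $\mathcal C_y$.

\medskip
{\bf Step 3.} \emph{We conclude.}

Take $y$, $C$ and $C'$ as above. The monodromy groups of $C$ and $C'$ at $y$ both preserve the compact set $\{v\in\mathcal C_y:|v|_{h_C}=1\}$, which spans $\VV_y$. So they generate a relatively compact subgroup of ${\rm GL}(\VV_y)$, and they preserve a common positive Hermitian form. By Schur's lemma, $h_C(y)$ and $h_{C'}(y)$ are both multiples of this form. They have the same determinant, hence they are equal.

By continuity, the smooth family of metrics $h_C(y)$ is constant on the fibres of $\mathcal U$ over $U$. It descends to a smooth metric on $\VV|_U$. The curvature $\Omega$ of this metric satisfies $\Omega(w,\bar w)=0$ whenever $w$ is tangent to a curve of $B$. Such vectors are dense, so $\Omega=0$.
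\end{proof}

\subsection{Proof of Theorem \ref{t_flat}}

\begin{proof}
A weakly positive sheaf of rank one has non-negative degree. So Theorem \ref{t_wp} and our hypothesis give $\deg\Ktr=0$. The same theorem then gives $\deg\EE\leq0$ for every saturated subsheaf $\EE\subset\Ftr$. Thus $\Ftr$ is semistable of degree zero.

Let $0=\EE_0\subset\dots\subset\EE_h=\Ftr$ be a Jordan--H\"older filtration, with factors $\VV_a=(\EE_a/\EE_{a-1})^{**}$. Put $\NN_a=\det\EE_a^*\otimes\Ktr$. Each $\NN_a$ has degree zero and is weakly positive by Theorem \ref{t_wp}. By Corollary \ref{c_rank1} it is Hermitian flat, and hence so is $\det\VV_a=\NN_{a-1}\otimes\NN_a^{-1}$.

The sheaf $\VV_a\otimes\NN_{a-1}^{-1}$ is stable, and its dual is weakly positive by Theorem \ref{t_wp}. Proposition \ref{p_stable} shows that it is Hermitian flat. Therefore $\VV_a$ is Hermitian flat.

Suppose now that $X$ is smooth. Then $\Ktr=\NN_0$ is numerically trivial. Let $S$ be a very general complete intersection surface, with $S=X$ if $n=2$. The restriction of $\Ftr^*\otimes\Ktr$ to $S$ is a vector bundle with $c_1\equiv0$. It is weakly positive, since this amounts to countably many non-empty open conditions on $S$. By Theorem \ref{t_smooth}(1) it is numerically flat. Hence $c_2(\Ftr)\cdot A^{n-2}=0$, and we conclude by Theorem \ref{t_smooth}(2).
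\end{proof}

\section{Algebraicity criteria}

We collect some consequences of Theorems \ref{t_wp} and \ref{t_flat}.

\subsection{Subsheaves of non-negative slope}

\begin{thm}\label{t_crit}
Let $\cS\subset T_X$ be a subsheaf with $\mu_{\min}(\cS)\geq0$. Suppose that every morphism from $\cS$ to a Hermitian flat sheaf is zero. Then the foliation generated by $\cS$ is algebraically integrable.
\end{thm}

\begin{proof}
Put $\cS_1=\cS$ and $\cS_{i+1}=\cS_i+[\cS,\cS_i]$. The bracket induces an $\OO_X$-linear surjection from the ordinary tensor product of $\cS$ and $\cS_i$ onto $\cS_{i+1}/\cS_i$. In characteristic zero $\mu_{\min}$ is additive under tensor products. So $\mu_{\min}(\cS_i)\geq0$ for all $i$, by induction. The foliation $\FF$ generated by $\cS$ is the saturation of $\cS_i$ for $i\gg0$, and thus $\mu_{\min}(\FF)\geq0$.

If the map $\cS\to\Ftr$ were non-zero, it would induce a non-zero map to some Jordan--H\"older factor of $\Ftr$. This is excluded by Theorem \ref{t_flat} and our hypothesis. So $\cS\subset\Falg$, and therefore $\FF=\Falg$.
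\end{proof}

The next corollary concerns the algebraicity step of the Beauville--Bogomolov decomposition, cf.~\cite{Druel18,HP19}. It allows log canonical singularities and does not require $K_X\equiv0$.

\begin{cor}
Suppose that $X$ is $\mathbb Q$-factorial and log canonical, and that $-K_X$ is nef. Let $\cS$ be a direct summand of $T_X$ with no non-zero morphism to a Hermitian flat sheaf. Then the foliation generated by $\cS$ is algebraically integrable.
\end{cor}

\begin{proof}
Under these hypotheses on $X$, every torsion free quotient of $T_X$ has non-negative degree, by \cite{Ou23}. So $\mu_{\min}(\cS)\geq0$, and Theorem \ref{t_crit} applies.
\end{proof}

\begin{cor}
Let $X$ be a simply connected projective manifold and let $\FF$ be a foliation with $\mu_{\min}(\FF)\geq0$. Then $\Ftr$ is a trivial vector bundle. In particular, $\FF$ is algebraically integrable if $H^0(X,\FF^*)=0$.
\end{cor}

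\begin{proof}
Hermitian flat bundles on $X$ are trivial and $H^1(X,\OO_X)=0$. So every numerically flat bundle is trivial, and we may apply Theorem \ref{t_flat}.
\end{proof}

\subsection{Foliations of arbitrary slope}

\begin{cor}\label{c_curves}
Let $\FF$ be a foliation on $X$, and let $X^\circ\subset X_{\rm reg}$ be the locus where it is locally free. Suppose that a very general point of $X$ lies in the image of a morphism $\nu\colon C\to X^\circ$ from a smooth projective curve, such that some non-zero subbundle $\EE\subset\nu^*\FF$ satisfies
\[
\deg\EE>\deg\nu^*K_\FF.
\]
Then $\Falg\neq0$.
\end{cor}

\begin{proof}
Otherwise $\FF=\Ftr$. We may take the point in all the open sets $U$ given by Proposition \ref{p_grass}, for every $s$ and for $\epsilon=1,1/2,1/3,\dots$. The subbundle $\EE$ lifts $\nu$ to the Grassmann bundle. Pulling back the sections and letting $\epsilon\to0$, we get $\deg\nu^*K_\FF-\deg\EE\geq0$, a contradiction.
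\end{proof}

\section{Some questions}

The twist in Theorem \ref{t_wp} arises because weights whose ratio exceeds $2$ depend on more than a tangent subspace.

\begin{q}
Is $\Ftr^*$ weakly positive for every foliation $\FF$?
\end{q}

On a singular variety, Theorem \ref{t_flat} describes the Jordan--H\"older factors of $\Ftr$ but not the extensions between them.

\begin{q}
Suppose that $X$ is normal and $\deg\Ftr\geq0$. Does $\Ftr|_{X_{\rm reg}}$ admit a flat connection?
\end{q}

The zero estimate uses projectivity in an essential way, although Theorem \ref{t_flat} can be stated for any K\"ahler class.

\begin{q}
Does Theorem \ref{t_flat} hold on compact K\"ahler manifolds, with $\Falg$ the largest subfoliation induced by a meromorphic map?
\end{q}

\begin{thebibliography}{HIM22}

\bibitem[BK08]{BK08}
V.~Balaji and J.~Koll\'ar, \emph{Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 183--211.

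\bibitem[BM16]{BM16}
F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, Foliation theory in algebraic geometry, Simons Symp., Springer, 2016, pp.~21--51.

\bibitem[Bos01]{Bost01}
J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

\bibitem[CP19]{CP19}
F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 1--49.

\bibitem[Dru18]{Druel18}
S.~Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. \textbf{211} (2018), 245--296.

\bibitem[EKL95]{EKL95}
L.~Ein, O.~K\"uchle, and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

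\bibitem[HIM22]{HIM22}
G.~Hosono, M.~Iwai, and S.~Matsumura, \emph{On projective manifolds with pseudo-effective tangent bundle}, J. Inst. Math. Jussieu \textbf{21} (2022), 1801--1830.

\bibitem[HP19]{HP19}
A.~H\"oring and T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. \textbf{216} (2019), 395--419.

\bibitem[KST07]{KST07}
S.~Kebekus, L.~Sol\'a Conde, and M.~Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. \textbf{16} (2007), 65--81.

\bibitem[LPT18]{LPT18}
F.~Loray, J.~V.~Pereira, and F.~Touzet, \emph{Singular foliations with trivial canonical class}, Invent. Math. \textbf{213} (2018), 1327--1380.

\bibitem[Nak90]{Nakayama90}
N.~Nakayama, \emph{On smooth exceptional curves in threefolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{37} (1990), 511--525.

\bibitem[Ou23]{Ou23}
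W.~Ou, \emph{On generic nefness of tangent sheaves}, Math. Z. \textbf{304} (2023).

\bibitem[Per01]{Pereira01}
J.~V.~Pereira, \emph{Vector fields, invariant varieties and linear systems}, Ann. Inst. Fourier \textbf{51} (2001), 1385--1405.

\bibitem[PT13]{PT13}
J.~V.~Pereira and F.~Touzet, \emph{Foliations with vanishing Chern classes}, Bull. Braz. Math. Soc. \textbf{44} (2013), 731--754.

\bibitem[Sim92]{Simpson92}
C.~T.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{75} (1992), 5--95.

\end{thebibliography}

\end{document}
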